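\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{On the shapes of the regions defined by homomorphism densities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The values taken on large graphs by $d$ linear combinations of homomorphism densities fill a compact region of $\RR^d$. We determine which sets arise in this way, up to a condition on how fast they can be computed. Every such region is a polynomial image of a H\"older cell, the part of a cube that lies above the graph of a H\"older function. The cell can be approximated to within $2^{-n}$ in nondeterministic time $2^{O(n)}$. Conversely, if a H\"older cell can be approximated in nondeterministic time $2^{o(n)}$, then each of its polynomial images is exactly such a region. In particular, every efficiently computable convex body is a region, every efficiently computable H\"older function is the solution of an extremal problem for two combinations of densities, and a region can have the homotopy type of any finite connected complex.
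\end{abstract}

\section{Introduction}

Write $p(F;G)$ for the probability that a random set of $|V(F)|$ vertices of a graph $G$ induces a copy of the graph $F$. To a list $\mc F=\{F_1,\ldots,F_k\}$ one associates the compact set $T(\mc F)\subseteq[0,1]^k$ of all limits of the vectors $(p(F_1;G),\ldots,p(F_k;G))$ along sequences of graphs $G$ of growing order. The quantities compared in an extremal problem are usually linear combinations of these coordinates, such as the density of monochromatic cliques or of not necessarily induced copies of a graph. We therefore call the image of a set $T(\mc F)$ under a linear map a \emph{density region}. The study of these sets goes back to Erd\H os, Lov\'asz and Spencer~\cite{ELS}.

Few density regions are known explicitly. The region of the edge and the triangle is given by the Kruskal--Katona theorem and a theorem of Razborov~\cite{Raz}. Reiher~\cite{Rei} treated larger cliques, and pairs of three-vertex graphs are handled in~\cite{GGHHKV,HLNPS}. Recent results on several cliques can be found in~\cite{BR,LLZ}. The boundaries obtained in these works consist of countably many algebraic pieces. Some of this regularity is general: Liu, Mubayi and Reiher~\cite{LMR} proved that a planar density region whose first coordinate is the edge density lies between the graphs of two continuous, almost everywhere differentiable functions.

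There is also much evidence of complexity. The validity of linear inequalities on $T(\mc F)$ is undecidable~\cite{HN11}. Hatami and Norin~\cite{HN19} asked how well-behaved the boundary of $T(\mc F)$ must be, and found a nowhere differentiable curve in a projection of a hyperplane section of such a set. Later it was shown that finitely many density constraints can force an arbitrary graph limit as a substructure~\cite{CKM}, and can encode infinite systems of polynomial inequalities~\cite{GKL}. The constructions in~\cite{CKM,GKL,HN19} describe the graph limits that satisfy a constraint exactly. Thus they determine a section of a region, and not the region itself.

This paper is concerned with the shape of the entire region. A \emph{H\"older cell} is the part of a unit cube that lies above the graph of a H\"older continuous function. Our main result, Theorem~\ref{thm:main}, says that \emph{density regions are the polynomial images of H\"older cells}, up to a condition on computability. Every region is the image of a cell that can be approximated in exponential time, and every image of a cell that can be approximated in subexponential time is a region. Some condition of this kind is unavoidable (Proposition~\ref{prop:generic}).

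For example, every efficiently computable convex body is a linear image of some $T(\mc F)$, and so is every finite union of boxes with connected interior. Every efficiently computable H\"older function on $[0,1]$, including nowhere differentiable ones, is the minimum of one combination of densities given the value of another. No hyperplane section is taken in any of these statements. On the other hand, a region with non-empty interior cannot have a cusp that is thinner than every polynomial.

The main step is a strong form of stability. The usual stability theorems say that if a constraint is violated by at most $\eps$, then the relevant densities are within some small power of $\eps$ of their intended values. To control a whole region we need an error of $\eps^m$, where $m$ is arbitrarily \emph{large} (Lemma~\ref{lem:key}). We first force the run of a Turing machine, with a stability exponent that is small but independent of the machine. The machine supplies the coefficients for several steps of Newton's method. We carry out these steps inside the algebra of quantum graphs, and each of them raises the exponent.

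Several ingredients have antecedents. Recognizing the parts of a graphon by their degrees is the method of~\cite{GKV}. Turing machines were encoded in graphons in an early version of~\cite{CKM}, and in hypergraph Tur\'an problems in~\cite{LL}. Our polynomials have an interval of critical values, as does Kupka's polynomial on Hilbert space~\cite{Kup}; see also~\cite{LRT}. The geometric part uses a variant of the uniformly polynomially cuspidal sets of Paw\l ucki and Ple\'sniak~\cite{PP}. A finite-dimensional relative of our problem, the description of the polynomial images of a ball, is studied in~\cite{FU}.

Section~\ref{sec:prel} fixes the terminology. Computations are forced in Section~\ref{sec:force}, and the error correction is the subject of Section~\ref{sec:correct}. The main theorem and its consequences are stated and proved in Section~\ref{sec:main}, and Section~\ref{sec:conc} discusses what remains open.

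\section{Preliminaries}\label{sec:prel}

Graphs are finite and simple, $\NN=\{1,2,\ldots\}$, and $[n]=\{1,\ldots,n\}$. Distances and balls in $\RR^k$ refer to the maximum norm, and balls are closed.

\subsection{Graphons and quantum graphs}

A \emph{graphon} is a symmetric Borel function $W\colon[0,1]^2\to[0,1]$. The \emph{homomorphism density} of a graph $F$ in $W$ is
\begin{equation}\label{eq:t}
t(F;W)=\int_{[0,1]^{V(F)}}\prod_{uv\in E(F)}W(x_u,x_v)\,dx .
\end{equation}
We extend $t$ linearly to \emph{quantum graphs}, the formal real linear combinations of graphs. A quantum graph is \emph{rational} if its coefficients are. Induced densities and homomorphism densities are rational linear combinations of each other, and graphons represent exactly the limits of convergent graph sequences~\cite{Lov,LS}. Hence the density regions in $\RR^d$ are the sets
$$\{(t(f_1;W),\ldots,t(f_d;W)) : W \text{ is a graphon}\},$$
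where $f_1,\ldots,f_d$ are quantum graphs. As $t$ is multiplicative over disjoint unions, a polynomial image of a density region is a density region.

Label $r$ pairwise non-adjacent vertices of $F$, and integrate in (\ref{eq:t}) only over the unlabeled ones. This assigns to each $W$ a function on $[0,1]^r$. Rational linear combinations of such assignments will be called \emph{expressible functions}. An expressible function is bounded uniformly in $W$. Expressible functions are closed under permuting the variables, adding dummy variables, and integrating out a variable. They are also closed under products, because gluing two graphs along an independent set creates no multiple edges. For $r=0$ they are the functions $t(f;W)$ with $f$ rational.

\subsection{Tensors}

Let $H$ be the real Hilbert space with orthonormal basis $e_1,e_2,\ldots$. A \emph{tensor} of order $r$ is an element of the Hilbert space $H^{\otimes r}=\ell^2(\NN^r)$. A \emph{system} is a finite list of tensors, normed as an element of the direct sum. Tensors of order two are Hilbert--Schmidt operators on $H$.

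A \emph{monomial} in a system is a product of entries of its members, in which no index occurs twice in one factor or more than twice in total, summed over the indices that occur twice. Its value is a tensor in the remaining indices. A \emph{tensor polynomial} is a list of rational linear combinations of monomials. Matrix products, transposes and inner products are examples, and a composition of tensor polynomials is a tensor polynomial. Merging the factors one at a time and applying the Cauchy--Schwarz inequality shows that the norm of a monomial is at most the product of the norms of its factors. Thus a tensor polynomial has bounded first and second derivatives on bounded sets.

These notions make sense over any separable Hilbert space. By an \emph{isometry} we mean a linear isometric embedding. An isometry acts on tensors by acting on every index, and this action commutes with tensor polynomials. Over a space $L^2(\nu)$, tensors are functions of several variables, and summation over an index is integration against $\nu$.

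\subsection{Local rules and Turing machines}\label{sec:rules}

Let $\Sigma$ be a finite set. A \emph{rule} is a pair $(J,\pi)$ with $J\subseteq[6]$ and $\pi\colon\{0,1,2\}^6\to\Sigma$. A map $\sigma$ from $\NN^6$ or $[N]^6$ to $\Sigma$ \emph{obeys} this rule if there is no $\bi=(i_1,\ldots,i_6)$ such that $i_j=1$ for all $j\in J$, and $\sigma(\bi+\bq)$ is defined and equals $\pi(\bq)$ for all $\bq\in\{0,1,2\}^6$.

Consider a Turing machine with one head and the tape $\NN^5$. Each cell has a read-only input track, which holds an arbitrary symbol of a finite input alphabet, and a work track, which is initially blank. The head starts at $(1,\ldots,1)$, and stays in place if it tries to leave the tape. Let $\Sigma$ be the set of possible contents of a cell, including the state of the head if it is present. The \emph{diagram} of an infinite run is the map $\NN^6\to\Sigma$ that records the contents of the cells, with time as the sixth coordinate. The next fact is standard.

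\begin{proposition}\label{prop:rules}
For every such machine there is a set of rules which is obeyed by the diagram of every infinite run, and which has the following property. If $N$ is large and the restriction of $\sigma\colon\NN^6\to\Sigma$ to $[N]^6$ obeys the rules, then the machine does not halt within $N/3$ steps on the input recorded in $\sigma(\cdot,1)$.
\end{proposition}

\begin{proof}
The new content of a cell is determined by the old contents of the cell and its neighbors, and by the set $J$ of its coordinates that equal $1$. We forbid all incorrect updates and the halting state. By rules with $6\in J$ we require that at time $1$ the work track is blank, the corner holds the head in its initial state, and no other cell holds a head. By induction on $s$, the map $\sigma$ agrees with the true run at a cell $x$ and a time $s$ whenever $\max_j x_j+s<N$. At time $s$ the coordinates of the head are at most $s$, and the claim follows.
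\end{proof}

\subsection{Efficient sets and H\"older cells}

A non-empty compact set $\Gamma\subseteq\RR^k$ is \emph{approximable in time $\mathsf T(n)$} if there is a nondeterministic algorithm with the following behavior on input $n$. Every branch stops within $\mathsf T(n)$ steps, and either fails or prints a point of $\mathbb Q^k$. The set of printed points is at Hausdorff distance at most $2^{-n}$ from $\Gamma$. We call $\Gamma$ \emph{efficient} if it is approximable in time $2^{o(n)}$.

A \emph{H\"older cell} is a set of the form
$$C_h=\{(x,y)\in[0,1]^k\times\RR : h(x)\le y\le1\},$$
where $h\colon[0,1]^k\to[0,1)$ satisfies $|h(x)-h(x')|\le C\|x-x'\|^\beta$ for some $C,\beta>0$. We say that a function is \emph{efficiently computable} if its value at a point with $n$-digit binary coordinates can be computed to within $2^{-n}$ in time $2^{o(n)}$. If $h$ is efficiently computable, then $C_h$ is efficient: guess a point with $O(n)$ digits, and test the inequality approximately.

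\section{Forcing computations}\label{sec:force}

In this section we show that quickly computable tensors can be forced with a stability exponent that does not depend on the tensors. Constants in the $O$-notation may depend on the alphabet, the rules and the machines involved. It is important that the exponents do not.

Equip $\NN$ with the probability measure $p$ given by $p_i=\frac1{i(i+1)}$, and identify $L^2(\NN,p)$ with $H$ by setting $e_i=p_i^{-1/2}\one_{\{i\}}$. The \emph{standard functions} of a map $\sigma\colon\NN^6\to\Sigma$ are
$$u(i)=\frac1i,\qquad b(i)=\one_{i=1},\qquad L(i,j)=i^{-8}\,\one_{j=i+1},\qquad X_a(\bi)=(i_1\cdots i_6)^{-4}\,\one_{\sigma(\bi)=a}\quad(a\in\Sigma).$$
We begin by storing them in a graphon.

\begin{lemma}\label{lem:realize}
For every finite set $\Sigma$ there are expressible functions $\chi\ge0$, $u$, $b$ of one variable, $L$ of two variables, and $X_a$ $(a\in\Sigma)$ of six variables, with the following property. Let $\nu_W$ be the measure $\chi(x)\,dx$ on $[0,1]$. For every $\sigma\colon\NN^6\to\Sigma$ there is a graphon $W_\sigma$ in which $u,b,L,X_a$ are almost everywhere the pullbacks of the standard functions of $\sigma$ under a measure preserving map $([0,1],\nu_{W_\sigma})\to(\NN,p)$.
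\end{lemma}

\begin{proof}
Let $Z$ range over the standard functions $b,L,X_a$, and let $r=r(Z)$ be the number of variables of $Z$. There is an integer $M$, independent of $\sigma$, with $\sum_{\bi}Z(\bi)/(p_{i_1}\cdots p_{i_r})\le M$ for all $Z$. Partition $[0,1]$ into a part $R$ of measure $9/10$, and parts $V$, $U$, $V_{Z,j}$ $(0\le j\le r(Z))$ of equal measure $\kappa$. Divide $V$, and each $V_{Z,j}$ with $j\ge1$, into blocks of measures $\kappa p_1,\kappa p_2,\ldots$. In $V_{Z,0}$ choose disjoint sets $I_{Z,\bi}$ of measure $\kappa Z(\bi)/(Mp_{i_1}\cdots p_{i_r})$, for $\bi\in\NN^r$.

For $j\ge1$, let $W_\sigma$ be $1$ between the $i$-th blocks of $V$ and $V_{Z,j}$, and between $I_{Z,\bi}$ and the $i_j$-th block of $V_{Z,j}$. Let it be $1/i$ between $U$ and the $i$-th block of $V$, and $0$ on all other pairs outside $R$.

Assign distinct rationals in $[1/10,9/10]$ to the parts, independently of $\sigma$. For $x\notin R$, let $W_\sigma(x,\cdot)$ be constant on $R$, with the value that makes the degree $\int W_\sigma(x,y)\,dy$ equal to the number assigned to the part of $x$. Then choose a constant value on $R\times R$ that gives the points of $R$ their assigned degree. All these values lie in $[0,1]$, since the complement of $R$ contributes at most $1/10$ to any degree.

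By interpolation, for each part $P$ there is a rational polynomial in the degree that equals the indicator of $P$ in every $W_\sigma$. Denote this expressible function by $\phi_P$. For an arbitrary graphon $W$ define $\chi=\phi_V^2/\kappa$, $u(x)=\kappa^{-1}\int W(x,y)\phi_U(y)\,dy$, and
$$Z(x_1,\ldots,x_r)=M\kappa^{-r-1}\int\phi_{V_{Z,0}}(z)\prod_{j=1}^rW(z,y_j)\,\phi_{V_{Z,j}}(y_j)\,W(y_j,x_j)\;dy\,dz.$$
In $W_\sigma$ the measure $\chi\,dx$ is uniform on $V$, and these functions take the standard values on the blocks of $V$.
\end{proof}

The next lemma shows that a graphon which nearly satisfies certain equations nearly has this form.

\begin{lemma}\label{lem:stable}
There is an absolute constant $\alpha_0>0$ such that for every $\Sigma$ and every set of rules there is a rational quantum graph $f$ for which $\tau(W)=t(f;W)$ is non-negative and satisfies the following.
\begin{enumerate}
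\item[(i)] If $\sigma\colon\NN^6\to\Sigma$ obeys the rules, then $\tau(W_\sigma)=0$.
\item[(ii)] Let $\eps>0$ be sufficiently small and $\tau(W)\le\eps$. Then there are a map $\sigma\colon\NN^6\to\Sigma$ that obeys the rules on a box $[N]^6$ with $N\ge\eps^{-\alpha_0}$, and an isometry $\iota\colon L^2(\nu_W)\to H$ that takes the system $(u,b,(X_a)_{a\in\Sigma})$ of $W$ to within $\eps^{\alpha_0}$ of the corresponding standard functions of $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\nu=\nu_W$, and $w(x)=(u(x_1)\cdots u(x_6))^4$ for $x\in[0,1]^6$. Consider the equations
\begin{gather}
\int1\,d\nu=1,\qquad\int b\,d\nu=\frac12,\qquad b(b-1)=0,\qquad b(u-1)=0,\label{eq:e1}\\
L(x,y)\big(L(x,y)-u(x)^8\big)=0,\qquad L(x,y)\big(u(y)(1+u(x))-u(x)\big)=0,\label{eq:e2}\\
(1+u(x))(1+2u(x))\int L(x,y)\,d\nu(y)=u(x)^{10},\label{eq:e3}\\
X_a(X_a-w)=0,\qquad\sum_{a\in\Sigma}X_a=w,\label{eq:e4}\\
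\big(X_a(x)-X_a(y)\big)\prod_{j=1}^6L(x_j,z_j)L(y_j,z_j)=0.\label{eq:e5}
\end{gather}
For each rule $(J,\pi)$ add the following equation in the $18$ variables $x_j^0,x_j^1,x_j^2$:
\begin{equation}\label{eq:e6}
\prod_{j\in J}b(x_j^0)\;\prod_{j=1}^6L(x_j^0,x_j^1)L(x_j^1,x_j^2)\prod_{\bq\in\{0,1,2\}^6}X_{\pi(\bq)}(x_1^{q_1},\ldots,x_6^{q_6})=0.
\end{equation}
The \emph{residual} of an equation is the difference of its two sides. Let $\tau(W)$ be the sum of the squared $L^2$-norms of the residuals, taken with respect to powers of $\nu$. This is an expressible function. The standard functions of a map that obeys the rules satisfy all the equations, which proves (i). We prove (ii) in three steps.

\medskip\noindent\emph{Step 1: the blocks.} Put $\delta=\eps^{1/4}$, $\eta=\delta^{1/2}$ and $n=\lfloor\delta^{-1/40}\rfloor$. The sets
$$B_i=\{x:|u(x)-1/i|\le i\eta\},\qquad i\in[n],$$
are disjoint. Each residual is at most $\delta$ in absolute value outside a set of measure $\delta^2$. Let $E_x$ be the set of $y$ for which a residual in (\ref{eq:e2}) exceeds $\delta$ in absolute value at $(x,y)$. Call $x$ \emph{typical} if $\nu(E_x)\le\delta$ and all one-variable residuals are at most $\delta$ in absolute value at $x$. The other points have measure $O(\delta)$.

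If $x$ is typical, then by (\ref{eq:e1}) the value $b(x)$ is within $2\delta$ of $0$ or $1$, and in the second case $x\in B_1$. The second case occurs on a set of measure $p_1+O(\delta)$, because $\int b\,d\nu=p_1+O(\delta)$.

Let $i<n$, let $x\in B_i$ be typical, and put $\phi(y)=L(x,y)/u(x)^8$. Since $u(x)\ge1/(2n)$, we have $\phi=O(n^8)$. For $y\notin E_x$ we have $\phi(y)(\phi(y)-1)=O(n^{16}\delta)$, so $\phi(y)$ is within $\eta$ of $0$ or $1$. In the second case (\ref{eq:e2}) also gives $|u(y)-u(x)/(1+u(x))|\le\eta$. As $s\mapsto s/(1+s)$ is $1$-Lipschitz for $s\ge0$, this implies $y\in B_{i+1}$. By (\ref{eq:e3}),
$$\int\phi\,d\nu=\frac{u(x)^2}{(1+u(x))(1+2u(x))}+O(n^8\delta)=p_{i+1}+O(n\eta).$$
Hence $|\phi-1|\le\eta$ on a subset of $B_{i+1}$ of measure $p_{i+1}+O(n\eta)$, where the constant does not depend on $i$. In particular $B_{i+1}$ contains a typical point.

By induction, $\nu(B_i)\ge p_i-O(n\eta)$ for all $i\in[n]$. The total measure is $1+O(\delta)$, and $p_1+\cdots+p_n=1-\frac1{n+1}$. Therefore
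\begin{equation}\label{eq:blocks}
\nu(B_i)=p_i+O(1/n)\qquad\text{for all } i\in[n].
\end{equation}
Together with the preceding two paragraphs, this shows that each of the following functions has $L^2$-norm $O(n^{-1/2})$: the function $b-\one_{B_1}$, the function $u-1/i$ on $B_i$, and the function $L-i^{-8}$ on $B_i\times B_{i+1}$.

\medskip\noindent\emph{Step 2: the map $\sigma$.} Let $N=\lfloor n^c\rfloor$, where $c\le1/4$ is a positive absolute constant to be specified. Then $\nu(B_i)\ge p_i/2$ for $i\le N+1$. Consider a function on a product of at most $18$ of the sets $B_1,\ldots,B_{N+1}$. Call it \emph{negligible} if its $L^2$-norm with respect to the normalized product measure is $O(N^Cn^{-1/2})$ for an absolute constant $C$. This applies in particular to constants. The equations have absolutely bounded degree, so one value of $C$ serves for the whole argument. We choose $c$ so that $N^C\le n^{1/4}$.

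All residuals are negligible. Since the functions involved are bounded, the residuals remain negligible when we replace $b$ by $1$ on $B_1$, $u$ by $1/i$ on $B_i$, and $L$ by $i^{-8}$ on $B_i\times B_{i+1}$. For $\bi\in[N]^6$ let $B_\bi=B_{i_1}\times\cdots\times B_{i_6}$. Taking $z_j\in B_{i_j+1}$ in (\ref{eq:e5}), we see that $X_a(x)-X_a(y)$ is negligible on $B_\bi\times B_\bi$. So on $B_\bi$ the function $X_a$ differs negligibly from its mean, which we write as $(i_1\cdots i_6)^{-4}m_a(\bi)$, and we may replace it by this mean as well.

By (\ref{eq:e4}), the numbers $m_a(\bi)(m_a(\bi)-1)$ and $\sum_am_a(\bi)-1$ are negligible. Hence there is a symbol $\sigma(\bi)$ such that $m_a(\bi)-\one_{\sigma(\bi)=a}$ is negligible for every $a$. Suppose that $\sigma$ violates a rule $(J,\pi)$ at $\bi$. Then $\prod_\bq m_{\pi(\bq)}(\bi+\bq)$ is close to $1$. But (\ref{eq:e6}), with $x_j^q\in B_{i_j+q}$, shows that this product is negligible. Thus $\sigma$ obeys the rules on $[N]^6$. Extend it arbitrarily to $\NN^6$.

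\medskip\noindent\emph{Step 3: the isometry.} Let $\iota$ send $\nu(B_i)^{-1/2}\one_{B_i}$ to $e_i$ for $i\le N$, and embed the orthogonal complement of these vectors in the closed span of $\{e_i:i>N\}$. The complement of $B_1\cup\cdots\cup B_N$ and the set $\NN\setminus[N]$ both have measure $O(1/N)$. So setting our functions and the standard functions to zero whenever an argument lies in these sets changes them by $O(N^{-1/2})$ in norm. What remains of $u,b,X_a$ is within $O(n^{-1/4})$ of step functions with the standard values. Finally, $\nu(B_i)/p_i=1+O(N^2/n)$ for $i\le N$, by (\ref{eq:blocks}). The distance in (ii) is therefore $O(N^{-1/2})$, and we can take $\alpha_0=c/400$.
\end{proof}

Let $Y(\omega)$, $\omega\in\{0,1\}^\NN$, be a family of systems, each consisting of a fixed number of tensors of order two and a fixed number of order four. We call the family \emph{$c$-admissible} if
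\begin{itemize}
\item for some $\lambda<1$, the entry with indices $i_1,\ldots,i_r$ is $O(\lambda^{i_1+\cdots+i_r})$, uniformly in $\omega$, and
\item the entries are rational, and a Turing machine that reads $\omega$ can compute all entries with indices at most $s$ in time $O(s^c)$.
\end{itemize}
The following lemma is the goal of this section.

\begin{lemma}\label{lem:tensors}
For every $c$ there is $\alpha=\alpha(c)>0$ with the following property. Let $Y(\omega)$ be a $c$-admissible family, and let $\mc V$ be a Turing machine with input $\omega$. Then there are a rational quantum graph $f$ with $\tau(W)=t(f;W)\ge0$, a measure $\nu_W$ with expressible density, and a system $Y_W$ of expressible functions, such that the following hold.
\begin{enumerate}
\item[(i)] If $\mc V$ never halts on $\omega$, then there is a graphon $W$ with $\tau(W)=0$ for which $Y_W$ is the image of $Y(\omega)$ under an isometry $H\to L^2(\nu_W)$.
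\item[(ii)] Let $\eps>0$ be sufficiently small and $\tau(W)\le\eps$. Then there are a sequence $\omega$ on which $\mc V$ does not halt within $\eps^{-\alpha}$ steps, and an isometry $\iota\colon L^2(\nu_W)\to H$ with $\|\iota Y_W-Y(\omega)\|\le\eps^\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma_l=p_ll^{-5}$, and let $v(\bi)=\prod_{j=1}^r i_j^{-4}p_{i_j}^{1/2}$ for $\bi\in\NN^r$. For large $l$ we have $\gamma_l\le\sum_{l'>l}\gamma_{l'}$. Hence the greedy algorithm writes every number in some neighborhood of $0$ as $\sum_l d_l\gamma_l$ with $d_l\in\{-1,0,1\}$. So there is an integer $M$ such that every entry of every member $Z$ of $Y(\omega)$ has an expansion
\begin{equation}\label{eq:digits}
Z_\bi=Mv(\bi)\sum_{l=1}^\infty d_Z(\bi,l)\gamma_l,\qquad d_Z(\bi,l)\in\{-1,0,1\}.
\end{equation}
The terms with $l>s$ contribute at most $Ms^{-5}$.

We design a machine $\mc M$ as in Section~\ref{sec:rules}. Its input consists of a sequence $\omega$, written along an axis, and of proposed digits $d_Z(\bi,l)$, written in the cells $(\bi,1,\ldots,1,l)$. It works in stages $s=1,2,\ldots$. In stage $s$ it simulates $s$ steps of $\mc V$ on $\omega$, and halts if $\mc V$ does. Then, for all $Z$ and all $\bi\in[s]^r$, it computes to within $Ms^{-5}$ the difference between $Z_\bi$ and the part of the right-hand side of (\ref{eq:digits}) with $l\le s$. It halts if a result exceeds $2Ms^{-5}$ in absolute value. The first $s$ stages take $O(s^{c'})$ steps, where $c'\ge1$ depends only on $c$.

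If $\mc V$ never halts on $\omega$ and (\ref{eq:digits}) holds, then $\mc M$ never halts. For an arbitrary input, let $\tilde Y$ be the system defined by the right-hand sides of (\ref{eq:digits}). If $\mc M$ completes stage $s$, then the entries of $\tilde Y-Y(\omega)$ with $\bi\in[s]^r$ are at most $4Ms^{-5}$ in absolute value, and the others are $O(v(\bi))$. Since $r\le4$, it follows that $\|\tilde Y-Y(\omega)\|=O(1/s)$.

Apply Proposition~\ref{prop:rules} to $\mc M$, and Lemma~\ref{lem:stable} to the resulting rules. For $a\in\Sigma$ let $d_Z(a)$ be the digit for $Z$ on the input track of $a$. Define the member of $Y_W$ that corresponds to $Z$ by
$$Z_W(x_1,\ldots,x_r)=M\sum_{a\in\Sigma}d_Z(a)\int X_a(x_1,\ldots,x_6)\Big(\prod_{r<j\le4}2b(x_j)\Big)u(x_5)\,2b(x_6)\,d\nu_W(x_{r+1})\cdots d\nu_W(x_6).$$
This is a tensor polynomial in $(u,b,(X_a)_a)$. On the standard functions of a map $\sigma$, its value is the system $\tilde Y$ of the input recorded in $\sigma(\cdot,1)$. Taking for $\sigma$ the diagram of an infinite run on an input that satisfies (\ref{eq:digits}), we obtain (i).

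If $\tau(W)\le\eps$, take $\sigma$ and $\iota$ from Lemma~\ref{lem:stable}. Then $\|\iota Y_W-\tilde Y\|=O(\eps^{\alpha_0})$, and by Proposition~\ref{prop:rules} the machine completes $\Omega(\eps^{-\alpha_0/c'})$ stages. So (ii) holds with $\alpha=\alpha_0/(2c')$.
\end{proof}

\section{Correcting errors}\label{sec:correct}

We now turn the small exponent of Lemma~\ref{lem:tensors} into an arbitrarily large one.

\begin{lemma}\label{lem:key}
Let $\Gamma\subseteq\RR^k$ be efficient and let $m\in\NN$. There are rational quantum graphs $f,g_1,\ldots,g_k$ such that $\tau(W)=t(f;W)$ and $g(W)=(t(g_1;W),\ldots,t(g_k;W))$ satisfy
$$\tau(W)\ge0\qquad\text{and}\qquad\dist(g(W),\Gamma)\le\tau(W)^m$$
for every graphon $W$. Moreover, every point of $\Gamma$ equals $g(W)$ for some $W$ with $\tau(W)=0$.
\end{lemma}

The proof is given at the end of the section. The digits of a point of $\Gamma$ will be stored in a rigid system of operators. Split $\omega\in\{0,1\}^\NN$ into $k+1$ interleaved sequences $\omega^0,\omega^1,\ldots,\omega^k$. For a rational $\theta\in(0,1)$ let $G(\theta,\omega)=(A,S,D_1,\ldots,D_k)$, where
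$$Ae_i=\theta^ie_i,\qquad Se_i=\theta^ie_{i+1},\qquad D_le_i=\omega^l_i\theta^ie_i.$$
The next lemma is one step of Newton's method. It improves an approximation to this system, at the price of replacing $\theta$ by $\theta^5$ and slightly rotating the basis. The coefficients $\mu$ of the step need to be known only roughly.

\begin{lemma}\label{lem:newton}
There is an absolute constant $c_0$ such that for every $k$ and every rational $\theta\in(0,1)$ there are a tensor polynomial $\Phi_\theta$ and systems $\mu(\theta,\omega)$ with the following properties.
\begin{enumerate}
\item[(i)] The families $G(\theta,\omega)$ and $\mu(\theta,\omega)$ are $c_0$-admissible, and $\Phi_\theta(G(\theta,\omega),\mu(\theta,\omega))=G(\theta^5,\omega)$.
\item[(ii)] If $\delta,\gamma\in(0,1]$, $\|Z-G(\theta,\omega)\|\le\delta$ and $\|\mu-\mu(\theta,\omega)\|\le\gamma$, then there is an orthogonal operator $U$ on $H$ with
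$$\|U-I\|_{\mathrm{op}}=O(\delta^{3/4})\qquad\text{and}\qquad\|U\Phi_\theta(Z,\mu)-G(\theta^5,\omega)\|=O(\delta^{3/2}+\gamma\delta).$$
The constants depend only on $\theta$ and $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operators $D_l$ are all treated alike, so we display only one of them, $D=\diag(\omega_i\theta^i)$. Write $G=G(\theta,\omega)$ and $G^+=G(\theta^5,\omega)$. Consider the tensor polynomials
$$\Psi(A,S,D)=(A^5,\ \theta^{-2}A^2SA^2,\ A^2DA^2)$$
and $\rho=(\rho_1,\ldots,\rho_5)$, where
\begin{gather*}
\rho_1=(A-\theta I)(A^2-\theta^2SS^\top),\qquad\rho_2=AS-\theta SA,\qquad\rho_3=S^\top S-A^2,\\
\rho_4=AD-DA,\qquad\rho_5=D^2-AD.
\end{gather*}
At $G$ we have $A^2-\theta^2SS^\top=\theta^2e_1e_1^\top$, and it is immediate that $\rho(G)=0$ and $\Psi(G)=G^+$. Define
$$\Phi_\theta(Z,\mu)=\Psi(\bar Z)-\mu\cdot\rho(\bar Z).$$
Here $\bar Z$ is obtained from $Z$ by replacing its first member with the symmetric part of that member. The system $\mu$ is a block matrix of tensors of order four, each acting on a matrix $R$ by $(\mu\cdot R)_{ij}=\sum_{i',j'}\mu_{iji'j'}R_{i'j'}$. The identity in (i) holds for any $\mu$. We will choose $\mu(\theta,\omega)$ so as to cancel the first-order error, up to a rotation.

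\medskip\noindent\emph{Removing a rotation.} Write $\bar Z=G+\dot G$ with $\dot G=(\dot A,\dot S,\dot D)$. Then $\dot A$ is symmetric and $\|\dot G\|\le\delta$. Let $\rho'$ and $\Psi'$ be the derivatives of $\rho$ and $\Psi$ at $G$. They are sums of products in which all factors but one are band matrices, so they make sense for arbitrary infinite matrices. Define a skew-symmetric, possibly unbounded, matrix $\xi$ by
$$\xi_{ii}=0,\qquad\xi_{ij}=\frac{\dot A_{ij}}{\theta^j-\theta^i}\quad(i\ne j).$$
We write $[\xi,G]$ for the list of commutators of $\xi$ with the members of $G$. Taking the commutator with $\xi$ is a derivation that commutes with transposition. Hence
\begin{equation}\label{eq:gauge}
\rho'[\xi,G]=[\xi,\rho(G)]=0\qquad\text{and}\qquad\Psi'[\xi,G]=[\xi,G^+].
\end{equation}
Let $\hat G=(\hat A,\hat S,\hat D)=\dot G-[\xi,G]$. By the choice of $\xi$, the matrix $\hat A=\diag(a_1,a_2,\ldots)$ is diagonal.

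\medskip\noindent\emph{Solving the linearized equations.} Let $R=(R_1,\ldots,R_5)=\rho'\dot G$. By (\ref{eq:gauge}) we have $R=\rho'\hat G$, and a direct computation gives
\begin{align*}
R_1(1,1)&=\theta^2a_1, & R_2(j+1,j)&=\theta^j(a_{j+1}-\theta a_j),\\
R_2(i,j)&=(\theta^i-\theta^{j+1})\hat S_{ij}\quad(i\ne j+1), & R_3(j,j)&=2\theta^j(\hat S_{j+1,j}-a_j),\\
R_4(i,j)&=(\theta^i-\theta^j)\hat D_{ij}\quad(i\ne j), & R_5(j,j)&=\theta^j\big((2\omega_j-1)\hat D_{jj}-\omega_ja_j\big).
\end{align*}
The first row yields
$$a_j=\theta^{j-3}R_1(1,1)+\sum_{l<j}\theta^{j-1-2l}R_2(l+1,l).$$
As $2\omega_j-1=\pm1$, the other two rows then determine $\hat S$ and $\hat D$. In this way the $(i,j)$ entry of each member of $\hat G$ is written as a linear combination of entries of $R$ with indices at most $\max(i,j)$, with coefficients $O(\theta^{-\max(i,j)})$. Since $\hat A$ is diagonal,
$$\Psi'\hat G=\Big(5A^4\hat A,\ \ \theta^{-2}\big(2A\hat ASA^2+A^2\hat SA^2+2A^2SA\hat A\big),\ \ 4A^3\hat AD+A^2\hat DA^2\Big).$$
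The $(i,j)$ entry of every term here is one of $a_i,a_j,\hat S_{ij},\hat D_{ij}$, multiplied by a factor $O(\theta^{2i+2j})$. Substituting, we obtain
\begin{equation}\label{eq:mu}
\Psi'\hat G=\mu(\theta,\omega)\cdot R,
\end{equation}
where the coefficients $\mu(\theta,\omega)$ do not depend on $\dot G$. The entry with indices $i,j,i',j'$ is $O(\theta^{i+j})$, and vanishes unless $i',j'\le\max(i,j)$. It is a sum of boundedly many terms of the form $\theta^{s}$ or $\theta^{s}/(\theta^{s'}-\theta^{s''})$, with exponents $O(i+j)$ and with rational coefficients determined by a single digit of $\omega$. So the entries decay exponentially, and can be computed in polynomial time with an absolute exponent. The same is clear for $G$, and (i) follows.

\medskip\noindent\emph{The error estimate.} We have $\Psi(\bar Z)=G^++\Psi'\dot G+O(\delta^2)$ and $\rho(\bar Z)=R+O(\delta^2)$, with $\|R\|=O(\delta)$. So (\ref{eq:gauge}) and (\ref{eq:mu}) give
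$$\Phi_\theta(Z,\mu)=G^++[\xi,G^+]+O(\delta^2+\gamma\delta).$$
Let $n\in\NN$ be the least integer with $\theta^n\le\delta^{1/4}$. Write $\xi=\xi_0+\xi_1$, where $\xi_0$ consists of the entries with $\min(i,j)\le n$. Since $|\xi_{ij}|=O(\theta^{-\min(i,j)}|\dot A_{ij}|)$, we have $\|\xi_0\|=O(\delta^{3/4})$. Multiplying $\xi_1$ on either side by a member of $G^+$ scales its $(i,j)$ entry by $O(\theta^{5\min(i,j)})$, and possibly shifts it by one place. Hence $\|[\xi_1,G^+]\|=O(\theta^{4n}\delta)=O(\delta^2)$. Finally,
$$e^{\xi_0}G^+e^{-\xi_0}=G^++[\xi_0,G^+]+O(\delta^{3/2}).$$
An orthogonal operator acts on tensors of order two by conjugation, so (ii) holds with $U=e^{-\xi_0}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Since $f$ can be multiplied by a large integer, it is enough to obtain $\dist(g(W),\Gamma)=O(\tau(W)^m)$. After a rational affine change of coordinates we may assume that $\Gamma\subseteq[0,1]^k$.

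The order of the following choices matters. Let $\alpha=\alpha(c_0)$ be the absolute constant given by Lemmas~\ref{lem:tensors} and~\ref{lem:newton}. Choose $\ell\in\NN$ with $\alpha(1+\ell/2)\ge m$. Then choose a rational $\theta\in(0,1)$ with $q:=\theta^{2\cdot5^\ell}\ge1/2$, and put $\theta_j=\theta^{5^j}$. Let
$$z(\omega)=\Big(\sum_{i=1}^\infty\omega^1_iq^i,\ \ldots,\ \sum_{i=1}^\infty\omega^k_iq^i\Big).$$
As $q\ge1/2$, every point of $[0,1]^k$ has this form.

Let $\mc V$ be the machine that works in rounds $n=1,2,\ldots$ as follows. In round $n$ it runs the approximation algorithm for $\Gamma$ on input $n$, taking the nondeterministic choices from fresh digits of $\omega^0$. It also computes $z(\omega)$ to within $2^{-n}$. It halts if the algorithm fails, or if the two points obtained are more than $2^{1-n}$ apart. Every point of $\Gamma$ equals $z(\omega)$ for some $\omega$ on which $\mc V$ never halts. Conversely, if $\mc V$ completes round $n$, then $\dist(z(\omega),\Gamma)\le2^{2-n}$. The first $n$ rounds take $2^{o(n)}$ steps. Consequently, for small $\eps$,
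\begin{equation}\label{eq:verify}
\dist(z(\omega),\Gamma)\le\eps^m\quad\text{whenever $\mc V$ does not halt on $\omega$ within $\eps^{-\alpha}$ steps.}
\end{equation}

Apply Lemma~\ref{lem:tensors} to $\mc V$ and the $c_0$-admissible family
$$Y(\omega)=\big(G(\theta_0,\omega),\ \mu(\theta_0,\omega),\ldots,\mu(\theta_{\ell-1},\omega)\big).$$
This gives $f$ and a system $Y_W=(Z_0,\mu_0,\ldots,\mu_{\ell-1})$. Define $Z_{j+1}=\Phi_{\theta_j}(Z_j,\mu_j)$, write $Z_\ell=(A,S,D_1,\ldots,D_k)$, and set
$$g(W)=(\langle A,D_1\rangle,\ldots,\langle A,D_k\rangle).$$
The coordinates of $g$ are scalar tensor polynomials in $Y_W$, so they are densities of rational quantum graphs. On $Y(\omega)$ the same polynomials take the value $z(\omega)$, because $\theta_\ell^2=q$. Thus Lemma~\ref{lem:tensors}(i) gives the last assertion of the lemma.

Suppose that $\tau(W)\le\eps$, with $\eps$ small. Take $\omega$ and $\iota_0=\iota$ from Lemma~\ref{lem:tensors}(ii), and put $\delta=\eps^\alpha$. We claim that for $0\le j\le\ell$ there is an isometry $\iota_j\colon L^2(\nu_W)\to H$ with
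$$\|\iota_jZ_j-G(\theta_j,\omega)\|=O(\delta^{1+j/2})\qquad\text{and}\qquad\|\iota_j\mu_i-\mu(\theta_i,\omega)\|=O(\delta^{3/4})\quad\text{for all }i.$$
This holds for $j=0$. Given $\iota_j$, apply Lemma~\ref{lem:newton}(ii) to $\iota_jZ_j$ and $\iota_j\mu_j$, and let $\iota_{j+1}=U\iota_j$. The error in $\iota_{j+1}Z_{j+1}$ is
$$O\big(\delta^{\frac32(1+j/2)}+\delta^{3/4}\delta^{1+j/2}\big)=O\big(\delta^{1+(j+1)/2}\big),$$
and $U$ moves each $\iota_j\mu_i$ by $O(\delta^{3/4})$. This proves the claim.

Isometries preserve inner products, so $\|g(W)-z(\omega)\|=O(\delta^{1+\ell/2})=O(\eps^m)$. By (\ref{eq:verify}), $\dist(g(W),\Gamma)=O(\eps^m)$. This gives the required bound when $\tau(W)$ is below some positive constant. For the remaining graphons it holds because $g$ is bounded.
\end{proof}

\section{The main result}\label{sec:main}

With Lemma~\ref{lem:key} available, we can give the precise form of the description announced in the introduction.

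\begin{theorem}\label{thm:main}
Let $K\subseteq\RR^d$.
\begin{enumerate}
\item[(i)] If $K$ is a density region, then $K$ is the image under a polynomial map of a H\"older cell that is approximable in time $2^{O(n)}$.
\item[(ii)] If $K$ is the image under a polynomial map of a H\"older cell that is approximable in time $2^{o(n)}$, then $K$ is a density region. If the map has rational coefficients, then $K$ is defined by rational quantum graphs.
\end{enumerate}
\end{theorem}

Both directions pass through the following notion. It asks that $K$ can be contracted to a point along polynomial curves that keep polynomially far from its boundary.

\begin{definition}
A \emph{funnel} for $K\subseteq\RR^d$ is a pair $(\Gamma,P)$, where $\Gamma\subseteq\RR^k$ is non-empty and compact and $P\colon\RR^k\times\RR\to\RR^d$ is a polynomial map, such that $P(\Gamma,0)=K$, the map $P(\cdot,1)$ is constant on $\RR^k$, and the following holds for some $c>0$ and $m\in\NN$. For all $z\in\Gamma$ and $s\in[0,1]$, the ball of radius $cs^m$ about $P(z,s)$ is contained in $K$.
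\end{definition}

Since $P(\cdot,1)$ is constant, $P$ is a constant plus $(1-s)$ times a polynomial map. So, for $s\in[0,1]$ and for $z,z'$ in a fixed bounded set,
\begin{equation}\label{eq:lip}
\|P(z,s)-P(z',s)\|\le C(1-s)\|z-z'\|.
\end{equation}

\begin{lemma}\label{lem:funnel}
If $K$ has a funnel $(\Gamma,P)$ with $\Gamma$ efficient, then $K$ is a density region. If $P$ has rational coefficients, then the quantum graphs can be taken rational.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:key} to $\Gamma$ and the exponent $m$ of the funnel. Let $r=\tau(W)/C_0$, where $C_0\in\NN$ is an upper bound for $\tau$. For a large integer $M$ let $s=1-(1-r)^M\in[0,1]$. The coordinates of $P(g(W),s)$ are densities of quantum graphs, and we show that the region they define is $K$. Every point of $K$ is attained by a graphon with $\tau(W)=0$.

Now let $W$ be arbitrary, and let $z\in\Gamma$ be nearest to $g(W)$. From $1-s\le e^{-Mr}\le(1+Mr)^{-1}$ we get $r\le s(1+Mr)/M$. By (\ref{eq:lip}),
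$$\|P(g(W),s)-P(z,s)\|\le Ce^{-Mr}(C_0r)^m\le\frac{CC_0^m}{M^m}\,e^{-Mr}(1+Mr)^m\,s^m.$$
The function $e^{-x}(1+x)^m$ is bounded for $x\ge0$. So if $M$ is large, the right-hand side is at most $cs^m$ for every $W$, and $P(g(W),s)\in K$.
\end{proof}

\begin{lemma}\label{lem:cells}
\begin{enumerate}
\item[(i)] Every H\"older cell $C_h$ has a funnel $(C_h,P)$ in which $P$ has rational coefficients.
\item[(ii)] A set with a funnel $(\Gamma,P)$ is a polynomial image of a H\"older cell. If $\Gamma$ is approximable in time $2^{O(n)}$, then so is the cell.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $|h(x)-h(x')|\le C\|x-x'\|^\beta$. Let $x_0$ be the center of $[0,1]^k$. Choose rationals $y_0,s_1\in(0,1)$ with $s_1y_0>\max h$, and let $c=\frac12\min(1-y_0,\ s_1y_0-\max h)$. Choose $m\ge1/\beta$ with $Cs_1^{m\beta-1}\le c$, and put
$$P((x,y),s)=\big((1-s^m)x+s^mx_0,\ (1-s)y+sy_0\big).$$
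Let $(x,y)\in C_h$, and let $(x',y')$ be within $cs^m$ of $P((x,y),s)$. Then $x'\in[0,1]^k$, $\|x'-x\|\le s^m$ and $y'\le1$. If $s\ge s_1$, then $y'\ge s_1y_0-c\ge h(x')$. If $s\le s_1$, then
$$y'\ge h(x)+s(y_0-h(x))-cs\ge h(x)+cs\ge h(x)+Cs^{m\beta}\ge h(x').$$
In both cases $(x',y')\in C_h$.

(ii) We may assume that $\Gamma\subseteq[0,1]^k$. By (\ref{eq:lip}), for $x\in[0,1]^k$ and $s\in[0,1]$ we have $P(x,s)\in K$ whenever $C(1-s)\dist(x,\Gamma)\le cs^m$. Choose an integer $C_1\ge(C/c)^{1/m}$ and a rational $s_1\in(0,1)$ with $C(1-s_1)\le cs_1^m$. The function
$$h(x)=\min\big(s_1,\ C_1\dist(x,\Gamma)^{1/m}\big)$$
is H\"older continuous, and $P(C_h)\subseteq K$. Equality holds because $\Gamma\times\{0\}\subseteq C_h$.

To approximate $C_h$, let $n'=m(n+C_2)$ for a large constant $C_2$. Obtain a point $z$ from the algorithm for $\Gamma$ on input $n'$, and guess a point $(x,y)\in[0,1]^{k+1}$ with $n'$-digit coordinates. Print it if $y+2^{-n-1}\ge\min(s_1,C_1\|x-z\|^{1/m})$, and fail otherwise.
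\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:cells}(i) and~\ref{lem:funnel}, an efficient H\"older cell is a density region defined by rational quantum graphs. This implies (ii).

For (i), suppose that $K$ is defined by combinations of graphs with at most $v$ vertices, where $v\ge2$. Let $F_1,\ldots,F_k$ be the non-isomorphic connected graphs with between $2$ and $v$ vertices, and let $v_i=|V(F_i)|$. Let $T$ be the set of the vectors $(t(F_i;W))_{i\in[k]}$. By multiplicativity, $K$ is a polynomial image of $T$.

Erd\H os, Lov\'asz and Spencer~\cite{ELS} proved that $T$ has non-empty interior. Say it contains the ball of radius $c$ about $y^0$. Take graphons with density vectors $x$ and $y$, and form their disjoint union with weights $1-s$ and $s$. Since the $F_i$ are connected, its density vector is $((1-s)^{v_i}x_i+s^{v_i}y_i)_{i\in[k]}$. Letting $y$ range over the ball, we see that $T$ contains the ball of radius $cs^v$ about
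$$P(x,s)=\big((1-s)^{v_i}x_i+s^{v_i}y^0_i\big)_{i\in[k]}.$$
Thus $(T,P)$ is a funnel for $T$.

The homomorphism density vector of a finite graph belongs to $T$. For the $W$-random graph on $N$ vertices, the expected squared distance between this vector and that of $W$ is $O(1/N)$; see~\cite{LS}. So $T$ can be approximated in time $2^{O(n)}$ by guessing a graph on $O(4^n)$ vertices and printing its densities. Lemma~\ref{lem:cells}(ii) completes the proof.
\end{proof}

We list some families of sets that occur. A \emph{convex body} is a compact convex set with non-empty interior.

\begin{corollary}\label{cor:examples}
\begin{enumerate}
\item[(a)] For every efficiently computable H\"older function $\psi\colon[0,1]\to\RR$ there are rational quantum graphs $f_1,f_2$ such that, for all $x\in[0,1]$,
$$\psi(x)=\min\{t(f_2;W):t(f_1;W)=x\}.$$
\item[(b)] Every efficient convex body is a density region.
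\item[(c)] Let $K\subseteq\RR^d$ be a finite union of images of efficient H\"older cells under invertible affine maps. If the interior of $K$ is connected, then $K$ is a density region.
\item[(d)] Every finite connected simplicial complex is homotopy equivalent to a density region.
\end{enumerate}
\end{corollary}

Part (a) applies, for instance, to Takagi's nowhere differentiable function $\sum_{j\ge0}2^{-j}\dist(2^jx,\mathbb Z)$.

\begin{proof}
For (a), rescale $\psi$ to take values in $[0,1)$ and apply Theorem~\ref{thm:main}(ii) to $C_\psi$. For (b), let $x_0$ be an interior point of the body $K$. The map $P(z,s)=(1-s)z+sx_0$ defines a funnel $(K,P)$, and Lemma~\ref{lem:funnel} applies.

For (c), Lemma~\ref{lem:cells}(i) provides the $j$-th set of the union with a funnel $(\Gamma_j,P_j)$ in which $\Gamma_j\subseteq\RR^d$ is efficient. We may use the same $c$ and $m$ for all $j$. The point $x_j=P_j(\cdot,1)$ is interior to $K$. By the Weierstrass theorem there is a polynomial path $\beta_j$ in the interior of $K$ with $\beta_j(0)=x_j$ and $\beta_j(1)=x_1$. Put
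$$\tilde P_j(z,s)=P_j\big(z,1-(1-s)^M\big)-x_j+\beta_j(s^{m+1}).$$
Choose $s_0>0$ such that $\|\beta_j(s^{m+1})-x_j\|\le cs^m/2$ for $s\le s_0$. For such $s$ and for $z\in\Gamma_j$, the ball of radius $cs^m/2$ about $\tilde P_j(z,s)$ lies in $K$, since $1-(1-s)^M\ge s$. For $s\ge s_0$, the point $\tilde P_j(z,s)$ tends uniformly to $\beta_j(s^{m+1})$ as $M\to\infty$. So for large $M$ it stays at a fixed positive distance from the complement of $K$. Lagrange interpolation in $j$ gives a polynomial map $P$ with $P((j,z),s)=\tilde P_j(z,s)$ and $P(\cdot,1)\equiv x_1$. Together with the efficient set $\bigcup_j\{j\}\times\Gamma_j$ it forms a funnel for $K$, and Lemma~\ref{lem:funnel} applies again.

For (d), recall that a finite simplicial complex is homeomorphic to a union of faces of a unit cube. The closed $\frac14$-neighborhood of this union has the same homotopy type. It is a finite union of boxes with connected interior, so (c) applies.
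\end{proof}

The first part of the theorem excludes many easily computable sets. The next corollary shows that the closure of $\{(x,y):0<x\le1,\ 0\le y\le e^{-1/x}\}$ is one of them.

\begin{corollary}\label{cor:cusps}
Let $K\subseteq\RR^d$ be a density region with non-empty interior. There are $c,C>0$ such that for every $x\in K$ and every $\eps\in(0,1]$, the set $K$ contains a ball of radius $c\eps^C$ whose center is within $\eps$ of $x$.
\end{corollary}

\begin{proof}
Write $K=Q(C_h)$ with $Q$ polynomial, and let $(C_h,P)$ be the funnel from Lemma~\ref{lem:cells}(i), with exponent $m$. By Sard's theorem, some $d\times d$ minor $\Delta$ of the derivative of $Q$ is a non-zero polynomial. Adding $s^my$ to $P$, for a small vector $y$, gives another funnel. So we may assume that $\Delta(P(\cdot,1))\ne0$.

The polynomials $s\mapsto\Delta(P(z,s))$ have degree at most some $D$, and share a non-zero value at $s=1$. By Lagrange interpolation, for $\eps\le1/2$ each of them has absolute value $\Omega(\eps^D)$ at some $s\in[\eps,2\eps]$. For this $s$, the quantitative inverse function theorem shows that the image under $Q$ of a ball of radius $\Omega(\eps^{m+D})$ about $P(z,s)$, contained in $C_h$, includes a ball of radius $\Omega(\eps^{m+2D})$ about $Q(P(z,s))$. This point is within $O(\eps)$ of $Q(z)$, and it remains to rescale $\eps$.
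\end{proof}

Finally, the assumption on approximability in Theorem~\ref{thm:main}(ii) cannot be dropped, even though real coefficients are allowed. Every convex body has a funnel, and so is a polynomial image of a H\"older cell, but most convex bodies are not density regions.

\begin{proposition}\label{prop:generic}
In the complete metric space of non-empty compact convex subsets of $\RR^2$ with the Hausdorff distance, the density regions form a meager set.
\end{proposition}

\begin{proof}
Consider the planar regions defined by combinations of graphs on at most $v$ vertices with coefficients in $[-v,v]$. They form a Lipschitz image of a finite-dimensional cube, and hence a compact family of finite Hausdorff dimension. Every non-empty open family of convex sets contains polygons with arbitrarily many vertices. Moving these vertices slightly gives homeomorphic copies of cubes of arbitrarily large dimension, so the open family has infinite Hausdorff dimension. Thus for each $v$ the convex regions in question form a closed nowhere dense set.
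\end{proof}

\section{Concluding remarks}\label{sec:conc}

\noindent{\bf The two running times.}
The two halves of Theorem~\ref{thm:main} have the same geometric condition, but we have not closed the gap between $2^{o(n)}$ and $2^{O(n)}$. We doubt that part (ii) holds with $2^{O(n)}$. The algorithm for $T$ in the proof of part (i) guesses only $O(16^n)$ bits, however large the graphs $F_i$ are, and there is no apparent reason why every exponential-time computation should have such short witnesses. This restriction disappears for hypergraphs of unbounded uniformity. Are their density regions exactly the polynomial images of the H\"older cells that are approximable in time $2^{O(n)}$?

\medskip

\noindent{\bf The sets $T(\mc F)$ before projection.}
Our results concern the linear images of the sets $T(\mc F)$. They do not say which sets occur when every coordinate is the density of a single graph, which is the setting of the differentiability question in~\cite{HN19}. Further restrictions do appear there. For example, the map $P$ in the proof of Theorem~\ref{thm:main}(i) shows that the region defined by the homomorphism densities of connected graphs is contractible, in contrast with Corollary~\ref{cor:examples}(d).

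\medskip

\noindent{\bf The measure of the boundary.}
Can the boundary of a density region in $\RR^d$ have positive Lebesgue measure? Apart from the running times, Theorem~\ref{thm:main} turns this into a question with no graphs in it. One would need a set of positive measure whose points can all be reached from its complement through polynomial cusps, which resembles a quantitative Nikodym set.

\end{document}
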